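\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{exams}[theo]{Examples}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\co}{co}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\io}{\iota}

\title{\bf The Steinitz rearrangement lemma\\[1ex]
for convex bodies of Gaussian measure one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Banaszczyk from 2012, any $n$ vectors in the Euclidean unit
ball whose sum is zero can be ordered so that all partial sums stay in a
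fixed multiple of a symmetric convex body, provided that the body has
Gaussian measure at least $1-1/(2n)$. We prove that Gaussian measure $1/2$
suffices. Equivalently, for every norm the partial sums can be kept below an
absolute multiple of the mean norm of a standard Gaussian vector, whatever
the dimension and the number of vectors. The case of the Euclidean norm is
the recently settled conjecture of Bergstr\"om. As applications we bound the
Steinitz constant of a normed space by its type constants, and extend the
Levy-Steinitz theorem to images under $\gamma$-summing operators.
\end{abstract}

\section*{Introduction}

The theorem of Levy and Steinitz on conditionally convergent series rests on
a finite statement \cite{St}: vectors $v_1,\ldots,v_n$ from the unit ball of a
$d$-dimensional normed space $X$ which add up to zero can be ordered so that
their partial sums are bounded independently of $n$. The best such bound is
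the Steinitz constant $s(X)$. Grinberg and Sevast'yanov \cite{GS} showed that
$s(X)\le d$. The estimate $s(\ell_2^d)=O(\sqrt d)$, known as Bergstr\"om's
conjecture, was proved in 2026 \cite{O}. For the history of the subject see
\cite{Ba} and \cite{AH}.

Applications to infinite dimensional spaces need two norms, one for the
vectors and one for their partial sums. In Banaszczyk's work on nuclear
spaces \cite{B1} both are Hilbertian. Here the first is the Euclidean norm
$|\cdot|$ and the second is arbitrary. If only one signed sum has to be
controlled, this situation is covered by the vector balancing theorem of
\cite{B2}: vectors with $|v_i|\le1$ have a signed sum in $5K$ whenever the
convex body $K$ has Gaussian measure $\gamma(K)\ge1/2$. For all partial sums
at once, \cite{B3} together with Chobanyan's transference principle \cite{C}
gives the following:
\begin{quote}\it
If $K\subset\R^d$ is a symmetric convex body with $\gamma(K)\ge1-1/(2n)$,
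then any $n$ vectors with $|v_i|\le1$ and $\sum v_i=0$ can be ordered so that
all partial sums lie in an absolute multiple of $K$.
\end{quote}
In terms of a norm and a standard Gaussian vector $G$, the resulting bound
has the order
\[
  \Ex\|G\|+\sqrt{\log n}\;\max_{|x|\le1}\|x\|\,.
\]
The second term is unbounded in $n$, so this estimate says nothing about
Steinitz constants. Removing the dependence on $n$ has been a central problem
in the area; see \cite{BJ} and \cite{DJJ}. For the Euclidean norm it is
removed in \cite{O}, even for signs in a prescribed order. For the maximum
norm, these results together give only the order
$\min\{\sqrt d,\sqrt{\log n}\}$ (see \cite[Section 1]{KL}).

We remove the second term for all norms:
\begin{quote}\it
There is an absolute constant $C$ such that, for every norm on $\R^d$, every
finite family with $|v_i|\le1$ and $\sum v_i=0$ has an ordering all of whose
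partial sums have norm at most $C\,\Ex\|G\|$.
\end{quote}
For symmetric bodies, rearrangements thus obey the same criterion
$\gamma(K)\ge1/2$ as a single signed sum.

The proof does not pass through signs in a prescribed order. Each vector
receives a probability distribution for the time at which it is to be used,
and these distributions are concentrated step by step. Section 1 collects the
rounding results which we need. They come from the recent preprints of Guo,
Fang and Lu \cite{GFL} and of Akbas and Sra \cite{AS1}, \cite{AS2}. Section 2
describes one step. It halves the time scale and keeps exact control of the
partial sums in those directions in which enough vectors are available. In
section 3 we bound the accumulated errors in the other directions, prove the
theorem and give examples. Section 4 contains the application to series in
Banach spaces.

\section*{Preliminaries}

All spaces are real. We write $|x|$ for the Euclidean norm, $|x|_1$ and
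$|x|_\infty$ for the $\ell_1$- and the maximum norm, and $x^2$ for the
coordinatewise square of a vector. For matrices, $\|\cdot\|$ is the operator
norm, $\|\cdot\|_{HS}$ the Hilbert-Schmidt norm and $\preceq$ the
semidefinite order. The standard Gaussian measure of any Euclidean space is
denoted by $\gamma$, and $G$ is a random vector with this law. The letter $C$
stands for absolute constants which may change from line to line. They never
depend on a parameter which has not yet been fixed.

A closed, absolutely convex set $K$ with $\gamma(K)\ge1/2$ contains the
Euclidean ball of radius $1/2$, since a narrower slab has measure less than
$1/2$. Its gauge is therefore $2$-Lipschitz with median at most $1$, and
Gaussian concentration gives $\Ex\|G\|_K\le C$.

Talagrand's majorizing measure theorem \cite{T} will be used in its convex
hull form: if a seminorm on $\R^d$ satisfies $\Ex\|G\|\le1$, then there are
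$t_1,t_2,\ldots\in\R^d$ with
\begin{equation}\tag{T}
  |t_j|^2\le\frac1{\log(j+1)}\qquad\text{and}\qquad
  \|z\|\le C\sup_j|\la t_j,z\ra|\quad\text{for all }z\in\R^d\,.
\end{equation}

\section{On rounding off coefficients}

Call a closed, absolutely convex set $K\subset\R^m$ \emph{ample} if there is
a probability density $\rho\in W^{1,1}(\R^m)$ which vanishes outside $K$ and
satisfies
\begin{equation}\label{fisher}
  \int_{\{\rho>0\}}\frac{\la\nabla\rho,x\ra^2}{\rho}\le|x|^2
  \qquad\text{for all }x\in\R^m\,.
\end{equation}
If the right side is replaced by $b^2|x|^2$, then $bK$ is ample. Finite
products of ample sets are ample, as one sees from the product density. The
use of Fisher information in vector balancing goes back to Smirnov and
Vershynin (see \cite{GFL}). The next result is the signing theorem of Guo,
Fang and Lu \cite[Corollary 2.3]{GFL}, in the form of
\cite[Proposition 3.2]{AS2}.

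\begin{theo}\label{signs}
If $K$ is ample and $|a_1|,\ldots,|a_n|\le1$, then
$\sum\varepsilon_ia_i\in4K$ for suitable signs $\varepsilon_i$. In
particular, $4K$ contains the Euclidean unit ball.
\end{theo}

We also need \cite[Lemma 3.3]{AS2}, which is based on
\cite[Proposition 3.8]{AS1}.

\begin{theo}\label{matrix}
Let $A_1,\ldots,A_m$ be symmetric matrices with $\|\sum A_i^2\|\le1$. Then
there is a probability density $\rho\in W^{1,1}(\R^m)$, vanishing outside
$\{x:\|\sum x_iA_i\|<1\}$, for which the left side of \eqref{fisher} is at
most $C\bigl(|x|^2+\|\sum x_iA_i\|_{HS}^2\bigr)$.
\end{theo}

\begin{lemma}\label{ample}
The set $CK$ is ample in each of the following cases:
\begin{itemize}
\item[{\rm(a)}] $K=[-1,1]^m$.
\item[{\rm(b)}] $K$ is closed and absolutely convex, and $\gamma(K)\ge1/2$.
\item[{\rm(c)}] $K=\{x:\|\sum x_iu_iu_i^T\|\le\sqrt{\alpha\beta}\}$, where
  $|u_i|^2\le\alpha$ and $\|\sum u_iu_i^T\|\le\beta$.
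\end{itemize}
\end{lemma}

\begin{proof}
For (a) take $\prod\cos^2(\pi x_i/2)$, which gives $b=\pi$.

For (b) let $\psi$ be the square root of the Gaussian density multiplied by
$(1-\dist(\cdot,K))_+$. It vanishes outside $3K$, and we have
$\int\psi^2\ge1/2$ and $\int\la\nabla\psi,x\ra^2\le\frac52|x|^2$. The
normalization of $\psi^2$ gives $b^2=20$.

For (c) put $A_i=u_iu_i^T/\sqrt{\alpha\beta}$. Then $\|\sum A_i^2\|\le1$.
The Gram matrix $(\la u_i,u_j\ra^2/\alpha\beta)$ of the $A_i$ has nonnegative
entries and row sums at most $1$. Hence $\|\sum x_iA_i\|_{HS}\le|x|$, and
Theorem \ref{matrix} applies.
\end{proof}

Signs for the set in (c) alone are, up to a constant, the subject of the
Kadison-Singer theorem \cite{MSS}. We use ampleness because conditions of all
three kinds will have to be met simultaneously. The passage from signs to
rounding is the binary argument of Lov\'asz, Spencer and Vesztergombi
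\cite{LSV}.

\begin{lemma}[the ``rounding lemma'']\label{round}
Let $\pi_1,\ldots,\pi_n$ be finitely supported probability vectors on $\Z$,
and let $Y$ be the space of all families $\xi=(\xi_i)$ with
$\supp\xi_i\subset\supp\pi_i$ and $\sum_p\xi_i(p)=0$. Call $\xi$ elementary if
one $\xi_i$ is a difference of two point masses and the others vanish. Let
finitely many ample sets $K_\nu\subset\R^{m_\nu}$ and linear maps
$T_\nu:Y\to\R^{m_\nu}$ be given, with
\[
  \sum_\nu|T_\nu\xi|^2\le b^2\qquad\text{for all elementary }\xi\,.
\]
Then there are $p_i\in\supp\pi_i$ such that $\xi=(\delta_{p_i}-\pi_i)_i$
satisfies $T_\nu\xi\in4bK_\nu$ for all $\nu$.
\end{lemma}

\begin{proof}
Passing to the product, we may assume that there is one set $K$ and one map
$T$. Suppose that all masses are multiples of $2^{-l}$, $l\ge1$. Each $\pi_i$
has an even number of masses which are odd multiples of $2^{-l}$. Pair them,
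and apply Theorem \ref{signs} to the images of the corresponding elementary
families. According to the signs, move the mass $2^{-l}$ within each pair.
Now all masses are multiples of $2^{-l+1}$, no support has grown, and $T$ maps
the change into $2^{-l}4bK$. Iteration settles the case of dyadic masses. The
general case follows by approximation, because $K$ is closed and there are
only finitely many choices of $(p_i)$.
\end{proof}

\section{The subdivision of schedules}

Fix $v_1,\ldots,v_n\in\R^d$ with $|v_i|\le1$ and $\sum v_i=0$. To avoid end
points we repeat the family periodically. Put $I=\{1,\ldots,n\}\times\Z$ and
$v_\io=v_i$ for $\io=(i,\nu)$, and write $Vx=\sum x_\io v_\io$ for finitely
supported $x\in\R^I$.

A \emph{schedule of level} $k\ge0$ is a family $(\pi_\io)_{\io\in I}$ of
finitely supported probability vectors on $\Z$ such that
$\pi_{(i,\nu+1)}(p+2^k)=\pi_{(i,\nu)}(p)$. All data at level $k$ will be
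periodic in this sense; choices are made on one period and then extended. The
\emph{counts} of the schedule are
\[
  c_\io(q)=\sum_{p\le q}\pi_\io(p),\qquad c(q)=(c_\io(q))_{\io\in I}\,.
\]
We say that $\io$ is \emph{alive} at $q$ if $c_\io(q-2)<1$ and
$c_\io(q+2)>0$. Otherwise $c_\io(q)\in\{0,1\}$.

For a sequence $\varphi$ on $\Z$, Chaikin's corner cutting rule \cite{Ch} is
\[
  (D\varphi)(2p-1)=\tfrac34\varphi(p-1)+\tfrac14\varphi(p),\qquad
  (D\varphi)(2p)=\tfrac14\varphi(p-1)+\tfrac34\varphi(p)\,.
\]
We call $p-1$ and $p$ the \emph{parents} of $2p-1$ and of $2p$. The
\emph{subdivision} of a schedule of level $k-1$ with counts $c$ is the
schedule $\bar\pi$ of level $k$ with counts $\bar c=Dc$. It distributes the
mass at $p$ over $2p-1,2p,2p+1$ in the proportions
$\frac14,\frac12,\frac14$. If $c_\io(q'+2)=0$, then $\bar c_\io(2q'+4)=0$, and
if $c_\io(q'-2)=1$, then $\bar c_\io(2q'-3)=1$. This shows:
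\begin{itemize}
\item[(N)] If $\io$ is not alive at some parent $q'$ of $q$, then after
subdivision it is not alive at $q$, and $\bar c_\io(q)=c_\io(q')$. This remains
true if $\bar\pi_\io$ is replaced by any probability vector on its support.
\end{itemize}

Let $R\ge2$ be a constant to be fixed below. Put $M=\sum_{i=1}^nv_iv_i^T$,
and for $j\ge0$ let $Q_j$ be the spectral projection of $M$ belonging to the
eigenvalues greater than $R2^j$. The ranges $H_j$ of
\[
  P_1={\rm id}-Q_1,\qquad P_j=Q_{j-1}-Q_j\quad(j\ge2)
\]
form an orthogonal decomposition of $\R^d$. Let $U_{\io j}=uu^T$ with
$u=M^{-1/2}Q_jv_\io$. Then $|u|^2\le(R2^j)^{-1}$ and
$\sum_{i=1}^nU_{(i,0)j}=Q_j$.

We shall divide $\{1,\ldots,n\}$, and with it $I$, into two \emph{pools},
numbered modulo $2$. A schedule of level $k$ is called \emph{regular} if it
has the following two properties:
\begin{itemize}
\item[(R1)] In pool $k$ all $\pi_\io$ are point masses. If $k=0$, the same
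holds in the other pool. If $k\ge1$, each $\pi_\io$ in the other pool has the
masses $\frac14+\alpha$, $\frac12-\alpha+\alpha'$, $\frac14-\alpha'$ at three
consecutive points, where $|\alpha|,|\alpha'|\le1/100$.
\item[(R2)] For each pool, each $p\in\Z$ and each $j\ge k$,
\[
  \Bigl\|\,2^{k+1}\sum_{\io\in\text{pool}}\pi_\io(p)U_{\io j}-Q_j\Bigr\|
  \le\tfrac12\,2^{-(j-k)/4}\,.
\]
\end{itemize}

\begin{lemma}\label{start}
If $R$ is large enough, the pools can be chosen so that the schedule
$\pi^0_{(i,\nu)}=\delta_\nu$ of level $0$ is regular.
\end{lemma}

\begin{proof}
For each $j$ with $Q_j\ne0$ take the set of Lemma \ref{ample}(c) with
$\alpha=(R2^j)^{-1}$ and $\beta=1$. Apply Theorem \ref{signs} to the product
of these sets and to the vectors $(2^{-j/4}e_i)_j$, where the $e_i$ are the
unit vectors of $\R^n$. We get signs with
$\|\sum_i\varepsilon_iU_{(i,0)j}\|\le CR^{-1/2}2^{-j/4}$ for all $j$. They
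define the pools.
\end{proof}

Now let $k\ge1$, let $\pi^{k-1}$ be a regular schedule of level $k-1$, and
let $\bar\pi$ be its subdivision. Denote by $B(q)$ the set of indices which
are alive at $q$ for $\bar\pi$. Each $\bar\pi_\io$ lives on at most seven
consecutive points, so $\io\in B(q)$ for at most ten consecutive $q$.

If $q'$ is a parent of $q$ and $\io\in B(q)$, then by (N) and (R1) the vector
$\pi^{k-1}_\io$ has mass at least $1/5$ at one of the points
$q'-1,\ldots,q'+2$. Hence (R2) gives
\begin{equation}\label{upper}
  \Bigl\|\sum_{\io\in B(q)}U_{\io j}\Bigr\|\le C2^{-k}\qquad(j\ge k-1)\,.
\end{equation}
With $C_1=C\sqrt R$ it follows that, for $a\in\R^d$ and $y\in\R^{B(q)}$,
\begin{equation}\label{band}
  \sum_{\io\in B(q)}\la a,P_kv_\io\ra^2\le C_1^2|P_ka|^2,\qquad
  |P_kVy|\le C_1|y|\,.
\end{equation}
Indeed, for $k\ge2$ test \eqref{upper} with $j=k-1$ on $M^{1/2}P_ka$. For
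$k=1$ use $\|MP_1\|\le2R$ and the fact that $B(q)$ contains at most ten copies
of each $i$. The second inequality is dual to the first.

To measure how indices cease to be alive we introduce weights. For a regular
schedule of level $k$ put $m^k_\io(q)=\mu^k_\io$ if $\io$ is alive at $q$, and
$m^k_\io(q)=0$ otherwise. Here $\mu^0_\io=2$, while for $k\ge1$ we take
$\mu^k_\io=1.1$ in pool $k$ and $\mu^k_\io=1$ in the other pool. For the
subdivision put $\bar m_\io(q)=\mu_\io^{k-1}1_{B(q)}(\io)$. By (N),
\begin{equation}\label{mbar}
  \bar m(q)\le m^{k-1}(q')\qquad\text{for both parents $q'$ of $q$}\,.
\end{equation}

\begin{lemma}[the ``subdivision lemma'']\label{sub}
There are absolute constants $R$ and $C_0\ge1$ with the following property.
Let $\pi^{k-1}$ be regular and let $s\ge1$ be an integer. Suppose that we are
given, periodically in $q$, closed, absolutely convex sets
$K(q)\subset\R^{B(q)}$ with $\gamma(K(q))\ge1/2$, and vectors
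$\omega(q)\in H_{k+s}$ with $|\omega(q)|\le2^{s/2}$. Then there is a regular
schedule $\pi^k$ of level $k$ with $\supp\pi^k_\io\subset\supp\bar\pi_\io$,
such that the change of counts $f=c^k-\bar c$ satisfies, for all $q$:
\begin{itemize}
\item[{\rm(a)}] $Q_kVf(q)=\omega(q)$.
\item[{\rm(b)}] $f(q)\in C_0K(q)$.
\item[{\rm(c)}] $m^k(q)\le0.92\,\bar m(q)+\zeta(q)$ coordinatewise, for some
  $\zeta(q)\in C_0K(q)$.
\end{itemize}
\end{lemma}

\begin{proof}
We round pool $k$ and use pool $k-1$ to achieve (a).

For $q\in\{2p-1,2p\}$ let $\Pi(q)\subset B(q)$ be the set of all $\io$ in pool
$k-1$ with $\pi^{k-1}_\io=\delta_p$. Let $V_q$ be the restriction of $Q_kV$ to
$\R^{\Pi(q)}$. By (R2) with $j=k$ we have $V_qV_q^T\succeq2^{-k-1}MQ_k$. So
$V_q$ has a linear right inverse $V_q^+$ on the range of $Q_k$ with
$|V_q^+z|^2\le2^{k+1}\la M^{-1}z,z\ra$. In particular,
\begin{equation}\label{inv}
  \|V_q^+\|\le\sqrt{2/R},\qquad|V_q^+\omega(q)|\le2/\sqrt R\,.
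\end{equation}

Let $\xi$ be a perturbation, as in Lemma \ref{round}, of the vectors
$\bar\pi_{(i,0)}$ of pool $k$. Extend it periodically, and by zero to the other
pool. The following vectors of $\R^{B(q)}$ depend linearly on $\xi$:
\begin{gather*}
  f'_\io(q)=\sum_{p\le q}\xi_\io(p),\qquad f''(q)=-V_q^+Q_kVf'(q),\\
  \zeta(q)=1.1\bigl(f'(q+2)-f'(q-2)\bigr)\,.
\end{gather*}
If $\xi$ is elementary and $q$ runs through one period, then
\[
  \sum_q|f'(q)|_1\le6,\qquad\sum_q|f''(q)|\le6\sqrt{2/R},\qquad
  \sum_q|\zeta(q)|\le14\,.
\]
For $j\ge k$ with $Q_j\ne0$ put
\[
  K_j(q)=\Bigl\{x\in\R^{B(q)}:\Bigl\|\sum_\io x_\io U_{\io j}\Bigr\|
  \le(R2^{j+k})^{-1/2}\Bigr\}\,.
\]
By \eqref{upper} and Lemma \ref{ample}(c), $CK_j(q)$ is ample. Lemmas
\ref{ample} and \ref{round} therefore yield a rounding $\xi$ of pool $k$ to
point masses such that, for all $q$ and $j$,
\begin{gather*}
  f'(q)+f''(q)\in CK(q),\qquad\zeta(q)\in CK(q),\qquad
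  |\sqrt R\,f''(q)|_\infty\le C,\\
  2^{-(j-k)/4}f'(q)\in CK_j(q),\qquad2^{-(j-k)/4}f''(q)\in CK_j(q)\,.
\end{gather*}
By \eqref{inv} and the last assertion of Theorem \ref{signs}, these relations
persist, with a larger $C$, when $V_q^+\omega(q)$ is added to $f''(q)$. Put
\[
  f(q)=f'(q)+f''(q)+V_q^+\omega(q),\qquad c^k=\bar c+f\,.
\]
Then (a) and (b) hold.

Let $\io$ belong to pool $k-1$, with $\pi^{k-1}_\io=\delta_p$. Its new masses
have the form in (R1) with $\alpha=f_\io(2p-1)$ and $\alpha'=f_\io(2p)$. These
numbers are at most $C/\sqrt R$ in modulus, so (R1) holds for large $R$.

We turn to (R2). For $\bar\pi$, the matrix in (R2) is an average of the
corresponding matrices for $\pi^{k-1}$. Its norm is thus at most
$\frac122^{-(j-k+1)/4}$. Since $\pi^k(p)-\bar\pi(p)=f(p)-f(p-1)$, the passage
to $\pi^k$ changes this matrix by at most
\[
  C\,2^{k+1}\,2^{(j-k)/4}(R2^{j+k})^{-1/2}=2CR^{-1/2}\,2^{-(j-k)/4}\,.
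\]
Hence (R2) holds for large $R$. We now fix such an $R$, for which Lemma
\ref{start} holds as well.

It remains to check (c), where both sides vanish outside $B(q)$. In pool
$k-1$ it follows from $1\le0.92\cdot1.1$. In pool $k$ we have
\[
  m^k_\io(q)=1.1\bigl(c^k_\io(q+2)-c^k_\io(q-2)\bigr)
  =1.1\bigl(\bar c_\io(q+2)-\bar c_\io(q-2)\bigr)+\zeta_\io(q)\,.
\]
For $k=1$ this suffices, as $\mu^0_\io=2$. For $k\ge2$ the vector
$\bar\pi_\io$ arises from $(1,2,3,4,3,2,1)/16$ by moving a mass of at most
$1/50$. So four consecutive points carry at most $0.77$, and
$1.1\cdot0.77<0.92$.
\end{proof}

\section{The rearrangement theorem for arbitrary norms}

The main result reads as follows.

\begin{theo}\label{main}
There is an absolute constant $C$ such that the following holds whenever
$v_1,\ldots,v_n\in\R^d$ satisfy $|v_i|\le1$ and $\sum v_i=0$.
\begin{itemize}
\item[{\rm(a)}] For every seminorm on $\R^d$ there is a permutation $\sigma$
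with
\[
  \max_{l\le n}\Bigl\|\sum_{i=1}^lv_{\sigma(i)}\Bigr\|\le C\,\Ex\|G\|\,.
\]
\item[{\rm(b)}] For every closed, absolutely convex set $K$ with
$\gamma(K)\ge1/2$ there is an ordering all of whose partial sums lie in $CK$.
\end{itemize}
\end{theo}

By (T), this will follow from an estimate for sums of exponentials.

\begin{prop}\label{expo}
There is an absolute constant $C_*$ with the following property. Let the
$v_i$ be as above, and let $w_a>0$ be weights on a finite set of vectors
$a\in\R^d$. Then there are a permutation $\sigma$ and a point $z\in\R^d$ such
that, for $l=0,\ldots,n$,
\[
  \sum_aw_a\exp\Bigl\la a,\,z+\sum_{i=1}^lv_{\sigma(i)}\Bigr\ra
  \le\sum_aw_a\exp\bigl(C_*(1+|a|^2)\bigr)\,.
\]
\end{prop}

We shall apply the subdivision lemma repeatedly, and choose $K(q)$ and
$\omega(q)$ so that a potential does not increase. Exponential potentials in
balancing problems go back to Spencer \cite{Sp}, and paying for rounding
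errors by a decreasing variance term is familiar from \cite{BDG}. Two further
difficulties arise here. First, the errors of first order must not add up
over the levels. They are charged to a reserve, which the drift $\omega$
fills $s$ levels in advance. Second, a single vector may stay alive along a
branch for arbitrarily many levels, and then its variance does not decrease.
Such vectors are \emph{marked}, and the potential takes the worst case over
their final counts. Only boundedly many marked vectors will be alive at any
point.

Fix an integer $N\ge(120C_0)^2$ and put
\[
  N_0=1900N,\qquad A=34\bigl(2C_0+\sqrt{N_0}\bigr),\qquad
  A'=C_1\bigl(\sqrt{N_0}+2A\bigr)\,.
\]
Fix an integer $s\ge1$ with $2^{s/2}\ge A'$. Then take $\Lambda$ sufficiently
large in terms of these constants, and finally $\Lambda'$ sufficiently large
in terms of $\Lambda$. All these numbers are absolute. Put
\[
  \varrho_k(a)^2=\sum_{j=k}^{k+s}|P_ja|^2,\qquad
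  \tau_k(a)=\sum_{l>k}\varrho_l(a)^2\le(s+1)|a|^2\,.
\]
For a finitely supported weight $m\ge0$ on $I$ let
\[
  |r|_m^2=\sum_\io m_\io r_\io^2,\qquad
  Y(m)=\bigl\{(\sqrt{m_\io}\,t_\io)_\io:|t|\le A\bigr\}\,.
\]
The set $Y(m)$ increases with $m$, and $\max_{y\in Y(m)}\la r,y\ra=A|r|_m$.
For $\lambda>0$, $\beta\in\R$ and $t\in[0,1]$ define
\[
  \vartheta_{\beta,\lambda}(t)=\frac\lambda{4N_0}
  \log\bigl(1-t+te^{4N_0\beta/\lambda}\bigr)-\beta t\,,
\]
and put $\vartheta_{0,0}=0$. This function vanishes at $0$ and $1$. By
Jensen's inequality and Hoeffding's lemma,
\begin{equation}\label{hoeff}
  0\le\vartheta_{\beta,\lambda}\le N_0\beta^2/\lambda\,.
\end{equation}

At level $k$ we shall have a regular schedule $\pi^k$ and a periodic set
$J_k\subset I$ of marked indices with
\begin{equation}\label{few}
  \sum_{\io\in J_k}m^k_\io(q)\le0.96\,N_0\qquad\text{for all }q\,.
\end{equation}
For every $a$ we shall also have a periodic vector $r^k_a\in\R^I$ which
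vanishes on $J_k$, and functions $E^k_a(q,x)$. Here $x\in[0,1]^I$ is such
that $x_{(i,\nu)}=1$ for $\nu$ near $-\infty$ and $x_{(i,\nu)}=0$ for $\nu$
near $+\infty$. We start with Lemma \ref{start} and with $J_0=\emptyset$,
$r_a^0=0$, $E^0_a=0$.

Let us describe the passage from $k-1$ to $k$, leaving the choice of
$J_k\supset J_{k-1}$, $K(q)$ and $\omega(q)$ to Lemma \ref{step}. Put
$a^{(k)}=(\la a,P_kv_\io\ra)_{\io\in I}$ and split
\begin{equation}\label{split}
  r_a^{k-1}+a^{(k)}=b'_a+e_a+r_a
\end{equation}
into vectors with disjoint supports. The vector $b'_a$ is the part on
$J_{k-1}$. The vector $e_a$ consists of those other coordinates whose modulus
exceeds $\Lambda^{-3/4}$, and $r_a$ is the rest. Once $J_k$ is chosen, split
further
\[
  r_a=b''_a+r^k_a,\qquad b''_a=r_a1_{J_k}\,,
\]
and put $b_a=b'_a+b''_a$. Let $\lambda_\io=|P_kv_\io|^2$ on $J_{k-1}$ and
$\lambda_\io=1$ on $J_k\setminus J_{k-1}$. Note that
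\begin{equation}\label{old}
  b_{a\io}^2\le\lambda_\io|P_ka|^2\qquad(\io\in J_{k-1})\,.
\end{equation}
Lemma \ref{sub} provides $\pi^k$ and $f$. Write
$\bar E_a(\cdot,x)=DE_a^{k-1}(\cdot,x)$ and define
\begin{equation}\label{rec}
\begin{split}
  E^k_a(q,x)=\bar E_a(q,x)&+\la r^k_a,f(q)\ra+\la a,\omega(q)\ra
   +\sum_{\io\in B(q)}|e_{a\io}|\\
  &+\la b_a,x-\bar c(q)\ra
   +\sum_{\io\in J_k}\vartheta_{b_{a\io},\lambda_\io}(x_\io)\,.
\end{split}
\end{equation}
All sums have finitely many nonzero terms. The potential is
\begin{equation}\label{pot}
  \Phi_k(q)=\sup_{x,y,u}\sum_aw_a\exp\Bigl(E^k_a(q,x)+\la r^k_a,y\ra
  +\la a,u\ra+\Lambda|r_a^k|^2_{m^k(q)}+\Lambda'\tau_k(a)\Bigr)\,.
\end{equation}
The supremum is taken over all $x\in[0,1]^I$ which agree with $c^k(q)$ at the
indices not alive at $q$, all $y\in Y(m^k(q))$, and all
$u=\sum_{j=k+1}^{k+s}u_j$ with $u_j\in H_j$ and $|u_j|\le A'$.

\begin{lemma}\label{step}
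The sets $J_k$, $K(q)$ and the vectors $\omega(q)$ can be chosen so that
\eqref{few} holds and $\max_q\Phi_k(q)\le\max_q\Phi_{k-1}(q)$.
\end{lemma}

\begin{proof}
Fix $q$ and drop it from the notation. The vectors in \eqref{split}, and
their parts, are from now on restricted to $B=B(q)$. On this set
$1\le\bar m\le2$. Let $\Omega$ be the cube of all $x\in[0,1]^I$ which agree
with $\bar c$ outside $B$. Put
\[
  \bar\Phi=\sup_{x,y,u}\sum_aw_a\exp\Bigl(\bar E_a(x)+\la r^{k-1}_a,y\ra
  +\la a,u\ra+\Lambda|r_a^{k-1}|^2_{\bar m}+\Lambda'\tau_{k-1}(a)\Bigr)\,,
\]
where $x\in\Omega$, $y\in Y(\bar m)$, and $u=\sum_{j=k}^{k+s-1}u_j$ with
$u_j\in H_j$, $|u_j|\le A'$. By (N), \eqref{mbar} and the convexity of the
exponential function, $\bar\Phi$ is at most the larger of the values of
$\Phi_{k-1}$ at the parents of $q$. So it suffices to achieve \eqref{few} and
$\Phi_k(q)\le\bar\Phi$.

\medskip\noindent{\it Step 1: Reference weights.}
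Write $X_a=|r_a|^2_{\bar m}$ and $\varrho_a=\varrho_k(a)$, and put
\[
  F_a(x)=w_a\exp\bigl(\bar E_a(x)+0.92\,\Lambda X_a+\Lambda'\tau_k(a)
  +|e_a|_1+N_0^2\varrho_a^2\bigr)\,.
\]
Let $x^*$ maximize $\sum_aF_a$ on $\Omega$, and let $W_a=F_a(x^*)$. These
numbers do not depend on the choices still to be made. We claim that
\begin{equation}\label{conc}
  \sum_aF_a(x)^2/W_a\le\sum_aW_a\qquad(x\in\Omega)\,.
\end{equation}
By \eqref{rec}, $F_a^2$ is on $\Omega$ a constant times a product of powers
of positive affine functions. Each $\io\in J_{k-1}\cap B$ contributes one
factor for every level since it was marked, with the exponent
$\lambda_\io/(2N_0)$ of that level. For fixed $\io$ these $\lambda_\io$ add up
to at most $1+|v_\io|^2\le2$. By \eqref{few} for $k-1$ and \eqref{mbar}, there
are at most $N_0$ such $\io$. So the exponents have sum at most $1$, and
$F_a^2$ is concave. The left side of \eqref{conc} is therefore concave, and
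its gradient at $x^*$ is twice that of $\sum F_a$. Hence it is maximal at
$x^*$, which proves \eqref{conc}.

\medskip\noindent{\it Step 2: The choices.}
Put
\[
  g=\sum_aW_ar_a,\qquad h=\sum_aW_ar_a^2,\qquad\hat a=\sum_aW_aa\,.
\]
Let $\omega=-A'P_{k+s}\hat a/|P_{k+s}\hat a|$, or $\omega=0$ if
$P_{k+s}\hat a=0$. In $B\setminus J_{k-1}$ select $N$ indices with the largest
$|g_\io|$ and $N$ indices with the largest $h_\io$. If there are fewer than
$N$ indices, select all of them. Let $J_k$ consist of $J_{k-1}$ and the
indices selected at all points $q$.

An index in $B$ can only be selected at a point within distance $9$ of $q$.
So $B$ contains at most $38N$ newly marked indices, and
\begin{equation}\label{few2}
  \#(J_k\cap B)\le\sum_{\io\in J_k}\bar m_\io\le0.96\,N_0+76N=N_0\,.
\end{equation}
The vectors $g'=\sum W_ar^k_a$ and $h'=\sum W_a(r_a^k)^2$ arise from $g$ and
$h$ by deleting the coordinates in $J_k$. Thus
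$|g'|_\infty\le|g|/\sqrt N$ and $|h'|_\infty\le|h|_1/N$, which gives
\begin{equation}\label{flat}
  |(g')^2|\le|g|^2/\sqrt N,\qquad|h'|\le|h|_1/\sqrt N\,.
\end{equation}

Let $K(q)$ be the set of all $\xi\in\R^B$ which satisfy
\begin{equation}\label{K1}
  |\la t,\xi\ra|\le2|t|\qquad\text{for }t=g',\ h',\ (g')^2,\ 1_{J_k\cap B}
\end{equation}
and, for each of the two families $t_a=r^k_a$ and $t_a=\Lambda(r^k_a)^2$,
\begin{equation}\label{K2}
  \sum_aW_a\bigl(\cosh(6C_0\la t_a,\xi\ra)-1\bigr)
  \le10\sum_aW_a\bigl(e^{18C_0^2|t_a|^2}-1\bigr)\,.
\end{equation}
This set is closed and absolutely convex. Each condition in \eqref{K1} fails
with Gaussian probability less than $1/20$. By Markov's inequality, each
condition in \eqref{K2} fails with probability at most $1/10$. So
$\gamma(K(q))\ge1/2$. Having made these choices for all $q$, we apply Lemma
\ref{sub}. Its part (c), together with \eqref{few2} and \eqref{K1}, gives
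\[
  \sum_{\io\in J_k}m^k_\io\le0.92\,N_0+2C_0\sqrt{N_0}\le0.96\,N_0\,,
\]
which is \eqref{few}.

\medskip\noindent{\it Step 3: Terms of second order.}
Let $(x,y,u)$ be admissible in \eqref{pot}, and let $\Sigma$ be the
corresponding sum. Then $x\in\Omega$. The vector
\[
  u^\circ=P_kV\bigl((x-\bar c)1_{J_{k-1}}\bigr)
\]
satisfies $\la b'_a,x-\bar c\ra=\la a,u^\circ\ra$, and
$|u^\circ|\le C_1\sqrt{N_0}$ by \eqref{band}. In the last sum of \eqref{rec}
only indices from $B$ contribute. By \eqref{hoeff}, \eqref{old} and
\eqref{few2}, that sum is at most $N_0^2\varrho_a^2+N_0|b''_a|^2$. Moreover,
\[
  N_0|b_a''|^2+\Lambda|r^k_a|^2_{m^k}
  \le0.92\,\Lambda X_a+\Lambda\la(r^k_a)^2,\zeta\ra
\]
by Lemma \ref{sub}(c), since $0.92\,\Lambda\ge N_0$. It follows that
$\Sigma\le\sum_aF_a(x)e^{\eta_a}$, where
$\eta_a=\eta_{a1}+\eta_{a2}+\eta_{a3}$ and
\begin{gather*}
  \eta_{a1}=\la r^k_a,f\ra,\qquad\eta_{a2}=\Lambda\la(r^k_a)^2,\zeta\ra,\\
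  \eta_{a3}=\la r^k_a,y\ra+\la b_a'',x-\bar c\ra+\la a,u^\circ+u+\omega\ra\,.
\end{gather*}
Now use $2F_ae^{\eta_a}\le F_a^2/W_a+W_ae^{2\eta_a}$, then \eqref{conc}, and
the inequality $1+e^t\le t+2\cosh t$. We obtain
\begin{equation}\label{exp1}
  \Sigma\le\sum_aW_a\eta_a+\sum_aW_a\cosh2\eta_a\,.
\end{equation}
Put
\[
  \kappa_a=\frac{\Lambda X_a}{30}+\frac{\Lambda'\varrho_a^2}4,\qquad
  \Delta=\sum_aW_a(e^{\kappa_a}-1)\,.
\]
As $|r_a|_\infty\le\Lambda^{-3/4}$, both families in \eqref{K2} satisfy
$|t_a|^2\le\sqrt\Lambda\,X_a$. For large $\Lambda$ this gives
$18C_0^2|t_a|^2\le\kappa_a/20$. Further,
\[
  |\eta_{a3}|\le\bigl(2A+\sqrt{N_0}\bigr)\sqrt{X_a}+(s+2)A'\varrho_a\,,
\]
so $\cosh6\eta_{a3}\le e^{18\eta_{a3}^2}\le e^{\kappa_a/2}$ for large
$\Lambda$ and $\Lambda'$. Recall that $f,\zeta\in C_0K(q)$, and that
$e^{\theta t}-1\le\theta(e^t-1)$ for $0\le\theta\le1$. Therefore
\[
  \sum_aW_a(\cosh6\eta_{ai}-1)\le\Delta/2\qquad(i=1,2,3)\,.
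\]
Since $\cosh2\eta_a\le\frac13\sum_i\cosh6\eta_{ai}$, we arrive at
\begin{equation}\label{exp2}
  \sum_aW_a\cosh2\eta_a\le\sum_aW_a+\Delta/2\,.
\end{equation}

\medskip\noindent{\it Step 4: Terms of first order.}
We have
\[
  \sum_aW_a\eta_a=\la g',f\ra+\Lambda\la h',\zeta\ra+\la g',y\ra
  +\la g-g',x-\bar c\ra+\la\hat a,u^\circ+u+\omega\ra\,.
\]
By \eqref{K1}, \eqref{flat} and the choice of $N$,
\[
  \Lambda\la h',\zeta\ra\le\frac{2C_0\Lambda}{\sqrt N}\sum_aW_aX_a
  \le\frac12\sum_aW_a\kappa_a\le\frac\Delta2
\]
and
\[
  |g'|^2_{m^k}\le0.92\,|g|^2_{\bar m}+\la(g')^2,\zeta\ra
  \le0.94\,|g|_{\bar m}^2\,.
\]
Hence, by \eqref{K1}, \eqref{few2} and the choice of $A$,
\[
  \la g',f\ra+\la g',y\ra+\la g-g',x-\bar c\ra
  \le\bigl(2C_0+0.97A+\sqrt{N_0}\bigr)|g|_{\bar m}\le A|g|_{\bar m}\,.
\]
The choice of $\omega$ gives $\la\hat a,u_{k+s}+\omega\ra\le0$. Put
\[
  u^*=u^\circ+\sum_{j=k+1}^{k+s-1}u_j,\qquad
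  y^*_\io=\frac{A\bar m_\io g_\io}{|g|_{\bar m}},\qquad
  \eta_a^*=\la r_a,y^*\ra+\la a,u^*\ra\,,
\]
with $y^*=0$ if $g=0$. We have shown that
$\sum W_a\eta_a\le\sum W_a\eta^*_a+\Delta/2$. Together with \eqref{exp1} and
\eqref{exp2} this yields
\begin{equation}\label{exp3}
  \Sigma\le\sum_aW_a\bigl(e^{\kappa_a}+\eta^*_a\bigr)\,.
\end{equation}

\medskip\noindent{\it Step 5: Comparison with $\bar\Phi$.}
The triple $(x^*,y^*,u^*+P_kVy^*)$ is admissible for $\bar\Phi$, because
$|u^\circ+P_kVy^*|\le A'$ by \eqref{band}. As $y^*$ vanishes on $J_{k-1}$,
\eqref{split} gives
\[
  \la r_a^{k-1},y^*\ra+\la a,u^*+P_kVy^*\ra=\eta^*_a+\la e_a,y^*\ra
  \ge\eta_a^*-2A|e_a|_1\,.
\]
From $\alpha^2\ge0.99(\alpha+\beta)^2-99\beta^2$, \eqref{split} and
\eqref{band} we get
\[
  |r_a^{k-1}|^2_{\bar m}\ge0.99\bigl(X_a+|e_a|^2\bigr)
  -198\,C_1^2\varrho_a^2\,.
\]
Also $|e_a|_1\le\Lambda^{3/4}|e_a|^2$ and
$\tau_{k-1}(a)=\tau_k(a)+\varrho_a^2$. At our triple, the term of $\bar\Phi$
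belonging to $a$ is therefore at least $W_a$ times the exponential of
\[
  \eta^*_a+0.07\,\Lambda X_a
  +\bigl(0.99\,\Lambda-(2A+1)\Lambda^{3/4}\bigr)|e_a|^2
  +\bigl(\Lambda'-198\,C_1^2\Lambda-N_0^2\bigr)\varrho_a^2\,.
\]
For large $\Lambda$ and $\Lambda'$ this expression is at least
$\eta_a^*+2\kappa_a$, and also
\[
  |\eta^*_a|\le A\sqrt{X_a}+sA'\varrho_a\le\sqrt{\kappa_a}\,.
\]
Finally, $|\eta|\le\sqrt\kappa$ implies
\[
  e^{2\kappa+\eta}\ge e^\kappa(1+\kappa+\eta)\ge e^\kappa+\eta\,,
\]
since $(e^\kappa-1)\sqrt\kappa\le e^\kappa\min\{\kappa,1\}\sqrt\kappa
\le\kappa e^\kappa$. So $\bar\Phi$ is at least the right side of
\eqref{exp3}, and $\Sigma\le\bar\Phi$.
\end{proof}

We carry out the construction for $k=1,\ldots,L$, where $L=4n$. An upper
index $k$ now indicates the step to which an object belongs. Define points of
$\R^d$ by
\[
  z_0(q)=0,\qquad z_k(q)=(Dz_{k-1})(q)+Vf^k(q)\,.
\]

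\begin{lemma}\label{compare}
For all $q$ and $a$,
\[
  z_L(q)-z_L(0)=V\bigl(c^L(q)-c^L(0)\bigr)\qquad\text{and}\qquad
  \la a,z_L(q)\ra\le E^L_a\bigl(q,c^L(q)\bigr)\,.
\]
\end{lemma}

\begin{proof}
The identity $z_k(q)-z_k(q')=V(c^k(q)-c^k(q'))$ holds for $k=0$ because
$\sum v_i=0$. It follows for all $k$ from $c^k=Dc^{k-1}+f^k$.

For the inequality fix $q$, put $x=c^L(q)$, and write
$[\varphi]_k=(D^{L-k}\varphi)(q)$. This is an average of $\varphi$ over the
ancestors of $q$ at level $k$. We have
\[
  z_L(q)=\sum_{k=1}^L[Vf^k]_k,\qquad\sum_{k=l}^L[f^k]_k=x-[\bar c^{\,l}]_l\,.
\]
By Lemma \ref{sub}(a) and \eqref{split},
\[
  \la a,Vf^k\ra-\la a,\omega^k\ra=\Bigl\la\sum_{l\le k}a^{(l)},f^k\Bigr\ra
  =\Bigl\la r_a^k+\sum_{l\le k}(b^l_a+e^l_a),f^k\Bigr\ra\,.
\]
Changing the order of summation, we find
\[
  \la a,z_L(q)\ra=\sum_{k=1}^L\Bigl[\la r^k_a,f^k\ra+\la a,\omega^k\ra
  +\la b^k_a+e^k_a,x-\bar c^{\,k}\ra\Bigr]_k\,.
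\]
If $q'$ is an ancestor of $q$ at level $k$, then by (N) the vector
$x-\bar c^{\,k}(q')$ is supported by $B^k(q')$. Its entries lie in $[-1,1]$.
Since $\vartheta\ge0$, the claim follows by iterating \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{expo}]
At level $0$ there are $4n$ indices alive at each point. By (N) and the
selection rule in Step 2, the number of unmarked indices alive at $q$ is
either zero or smaller than the corresponding number at a parent. So at level
$L$ all indices which are alive are marked. By \eqref{few} there are at most
$N_0$ of them at each point.

Choose $p_\io\in\supp\pi^L_\io$ periodically. Each $i$ has exactly one copy
$\io$ with $0<p_\io\le2^L$. Let $\sigma$ list these copies by increasing
$p_\io$, with ties broken arbitrarily. Replacing $\pi^L_\io$ by
$\delta_{p_\io}$ changes the counts at $q$ only for indices which are alive at
$q$. Moreover, all $\io$ with $p_\io=q+1$ are alive at $q$. Put $z=z_L(0)$. By
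the identity in Lemma \ref{compare}, each point $z+\sum_{i\le l}v_{\sigma(i)}$
is within Euclidean distance $3N_0$ of some $z_L(q)$.

Take $x=c^L(q)$, $y=0$ and $u=0$ in \eqref{pot}. Lemmas \ref{step} and
\ref{compare} give
\[
  \sum_aw_ae^{\la a,z_L(q)\ra}\le\Phi_L(q)\le\max_{q'}\Phi_0(q')
  \le\sum_aw_a\exp\bigl(sA'|a|+(s+1)\Lambda'|a|^2\bigr)\,.
\]
It remains to apply all this with the weights $w_ae^{3N_0|a|}$ in place of
$w_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (a) we may assume that $\Ex\|G\|=1$. Take the $t_j$ from (T), and apply
Proposition \ref{expo} to the vectors $\pm\log(j+1)\,t_j$, $j\le j_0$, with the
weights $(j+1)^{-C_*-2}$. The right side is at most $2e^{C_*}$. Looking at
single terms on the left, we get
\[
  \Bigl|\Bigl\la t_j,\,z+\sum_{i=1}^lv_{\sigma(i)}\Bigr\ra\Bigr|
  \le C_*+2+\frac{C_*+\log2}{\log2}\qquad(j\le j_0,\ 0\le l\le n)\,.
\]
Subtracting the case $l=0$ removes $z$ at the cost of a factor $2$. One
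permutation serves for infinitely many $j_0$, and (T) gives (a). Part (b) is
part (a) for the gauge of $K$; see the preliminaries.
\end{proof}

Let $T_p(X)$, $1\le p\le2$, be the Gaussian type $p$ constant of $X$, so that
$\Ex\|\sum g_ix_i\|\le T_p(X)(\sum\|x_i\|^p)^{1/p}$ for independent standard
Gaussian variables $g_i$. For $p=1$ the next statement has the order of the
bound in \cite{GS}.

\begin{cor}\label{type}
Every $d$-dimensional normed space $X$ satisfies $s(X)\le C\,T_p(X)\,d^{1/p}$.
\end{cor}

\begin{proof}
Take the ellipsoid of minimal volume around the unit ball of $X$ as the
Euclidean ball. By John's theorem, the identity is a positive combination of
matrices $xx^T$ with $|x|=\|x\|=1$. By \cite{BSS}, at most $4d$ of these
vectors can be given weights $\alpha_i>0$ such that
${\rm id}\preceq\sum\alpha_ix_ix_i^T\preceq9\,{\rm id}$. Then
$\sum\alpha_i\le9d$, and
\[
  \Ex\|G\|\le\Ex\Bigl\|\sum\sqrt{\alpha_i}\,g_ix_i\Bigr\|
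  \le T_p(X)\Bigl(\sum\alpha_i^{p/2}\Bigr)^{1/p}\le C\,T_p(X)\,d^{1/p}\,.
\]
Now apply Theorem \ref{main}(a).
\end{proof}

\begin{exams}\hfill

\medskip\noindent
1. For the Euclidean norm, Theorem \ref{main} gives $C\sqrt d$, which is the
rearrangement part of \cite{O}. The vertices of a regular simplex show that
this order is optimal. So $\Ex\|G\|$ cannot be multiplied by a factor which
tends to zero with the dimension.

\medskip\noindent
2. For the maximum norm, vectors with $|v_i|\le1$ and sum zero can be ordered
with partial sums at most $C\sqrt{\log2d}$. Whether an absolute constant
suffices here is not decided by our theorem. For signs in a prescribed order
it does not, by an example of Kintali (see \cite[Section 1]{KL}).

\medskip\noindent
3. Any family of $m\times m$ matrices with Hilbert-Schmidt norm at most $1$
and sum zero has an ordering whose partial sums have operator norm at most
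$C\sqrt m$. The Euclidean theorem gives only $Cm$.
\end{exams}

\section{Domains of sums}

For a convergent series $\sum u_k$ in a Banach space $X$, let $S$ be the set
of the sums of its convergent rearrangements. Let $\Gamma$ be the space of
all $x'\in X'$ with $\sum|x'(u_k)|<\infty$, and let $\Gamma^\bot\subset X$ be
its annihilator. An operator $T$ from a Hilbert space $H$ into $X$ is
$\gamma$-summing if
\[
  \ell(T)=\sup\Ex\Bigl\|\sum g_iTe_i\Bigr\|<\infty\,,
\]
where the supremum is taken over all finite orthonormal systems $(e_i)$. The
Levy-Steinitz theorems for nuclear spaces in \cite{B1} and \cite{BD} are based
on Hilbert-Schmidt maps between Hilbert spaces. Theorem \ref{main} allows an
arbitrary Banach space as the range.

\begin{theo}\label{series}
Let $T:H\to X$ be $\gamma$-summing, and let $(h_k)$ be a null sequence in $H$
such that the series with the terms $u_k=Th_k$ converges in $X$. Then
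\[
  S=\sum_{k=1}^\infty u_k+\Gamma^\bot\,.
\]
\end{theo}

\begin{proof}
We follow the scheme of Steinitz and Banaszczyk. Let $S^e$ be the set of all
limits of subsequences of partial sums of rearrangements, and let $Z_m$ be
the set of all sums of finitely many $u_k$ with distinct indices $k\ge m$. By
\cite[Lemma 1.2]{BD},
\[
  S\subset S^e=\sum_{k=1}^\infty u_k+\bigcap_m\overline{Z_m}
  \subset\sum_{k=1}^\infty u_k+\bigcap_m\overline{\co Z_m}
  =\sum_{k=1}^\infty u_k+\Gamma^\bot\,.
\]
We show that both inclusions are equalities.

A point of $\co Z_m$ is a finite sum $\sum_{k\ge m}\alpha_ku_k$ with
$0\le\alpha_k\le1$. In the span of the corresponding $h_k$, the set
$\{h:\|Th\|\le2\ell(T)\}$ has Gaussian measure at least $1/2$. Lemmas
\ref{ample}(b) and \ref{round}, applied to distributions on $\{0,1\}$, show
that our point is within $C\ell(T)\sup_{k\ge m}|h_k|$ of $Z_m$. This bound
tends to zero and the $Z_m$ decrease. So the two intersections coincide.

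Now let $x\in S^e$. Cut a suitable rearrangement into consecutive finite
blocks such that the partial sums at the ends of the blocks tend to $x$. For a
block $F$ subtract from the $h_k$, $k\in F$, their mean, and apply Theorem
\ref{main}(a) to the seminorm $\|T\cdot\|$ on their span. We get an ordering
of $F$ along which the partial sums of the $u_k$ have norm at most
\[
  C\ell(T)\max_{k\in F}|h_k|+\Bigl\|\sum_{k\in F}u_k\Bigr\|\,.
\]
This tends to zero along the blocks, so the reordered series converges to
$x$.
\end{proof}

For instance, integration is a $\gamma$-summing operator from $L_2[0,1]$ into
$C[0,1]$, since Brownian motion has an integrable maximum. Hence the
Levy-Steinitz formula holds in $C[0,1]$ for every uniformly convergent series
of absolutely continuous functions with $u_k(0)=0$ and $\|u_k'\|_2\to0$.

\end{document}
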